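\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem*{mainthm}{Theorem 1}
\newtheorem*{cor}{Corollary}
\newtheorem*{thmtwo}{Theorem 2}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Frame Flow Ergodicity and Almost Parallel Complex Structures in Negative Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Brin conjectured that the frame flow of a closed, negatively curved $n$-manifold with holonomy $SO(n)$ is ergodic. We prove this for manifolds that are close to being K\"ahler, in every even dimension and for arbitrarily weak pinching. Given $n$ and $\delta>0$ there is an $\eps>0$ such that, if $-1\le K\le-\delta$ and some orthogonal almost complex structure satisfies $|\nabla J|\le\eps$, then either the frame flow is ergodic or the metric is locally K\"ahler. Consequently a K\"ahler metric can be deformed through negatively curved metrics with non-ergodic frame flow only by remaining locally K\"ahler. We also prove the conjecture for all conformally K\"ahler metrics, with no smallness assumption. The main tool is a Liouville theorem for twisted conformal Killing tensors of K\"ahler metrics of class $C^{1,\alpha}$.
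\end{abstract}

\section{Introduction}

The ergodic theory of frame flows in negative curvature was developed by Brin, who described the ergodic components by means of a compact group, the transitivity group \cite{Brin75,Brin82}. Brin and Gromov combined this description with the topology of spheres to prove ergodicity in all odd dimensions except 7 \cite{BG}. In even dimensions K\"ahler manifolds are counterexamples, since parallel translation preserves the complex structure. Brin conjectured that holonomy is the only obstruction: the frame flow should be ergodic whenever the holonomy group is $SO(n)$ (\cite{Brin82}, Conjecture 2.9).

Ergodicity holds for an open and dense set of negatively curved metrics \cite{Brin82}. The known geometric criteria in the remaining dimensions are pinching conditions. Brin and Karcher \cite{BK} and Burns and Pollicott \cite{BP} treated curvature close to constant. Ceki\'c, Lefeuvre, Moroianu and Semmelmann lowered the pinching constant to between about $0.27$ and $0.63$, depending on the dimension \cite{CLMS}. Zhang and Zhang have recently reached strict $1/4$-pinching \cite{ZZ}. No weaker pinching condition forces ergodicity, because complex hyperbolic manifolds are $1/4$-pinched.

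Below this threshold one has to separate the K\"ahler metrics from their non-K\"ahler neighbors, which satisfy nearly the same curvature inequalities. This is done by the following theorem. A metric is called \emph{locally K\"ahler} if its lift to the universal cover is K\"ahler. All manifolds are connected, and metrics are smooth unless stated otherwise.

\begin{mainthm}
For every even $n\ge4$ and every $\delta\in(0,1]$ there is an $\eps=\eps(n,\delta)>0$ with the following property. Let $M$ be a closed Riemannian $n$-manifold with $-1\le K\le-\delta$, carrying an orthogonal almost complex structure $J$ with $|\nabla J|\le\eps$. Then either the frame flow of $M$ is ergodic or $M$ is locally K\"ahler.
\end{mainthm}

We do not assume that $J$ is integrable or that $M$ admits any K\"ahler metric. The constant $\eps$ does not depend on the volume, the injectivity radius or the derivatives of the curvature. Theorem 1 does not prove Brin's conjecture in full, but it settles it around every K\"ahler metric.

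\begin{cor}
Let $M$ be a closed oriented manifold of dimension at least 4. Every negatively curved, locally K\"ahler metric on $M$ has a $C^2$-neighborhood in which a metric has ergodic frame flow if and only if it is not locally K\"ahler. The locally K\"ahler metrics form an open and closed subset of the space of negatively curved metrics with non-ergodic frame flow.
\end{cor}

Along conformal deformations no smallness is needed.

\begin{thmtwo}
Let $(M,g)$ be a closed, negatively curved manifold of dimension at least 4. Suppose that $e^{2\varphi}g$ is K\"ahler for some nonconstant function $\varphi$. Then the frame flow of $g$ is ergodic.
\end{thmtwo}

\noindent Nothing is assumed here about the curvature of the K\"ahler metric.

The proof starts from the reduction in \cite{CLMS}, recalled in Section \ref{sec:background}. If the flow is not ergodic, the transitivity group fixes a tensor, and this gives a flow-invariant field which is polynomial in the velocity. Its leading coefficient is a twisted conformal Killing tensor. In \cite{CLMS} and \cite{ZZ} such tensors are excluded by curvature estimates, which under weak pinching only bound the degree. We use complex geometry for the remaining degrees. In Section \ref{sec:liouville} we show that, on a K\"ahler manifold, a suitable derivative of such a tensor is holomorphic, and we deduce that bounded ones are parallel. In Section \ref{sec:almost} this is transferred to manifolds with small $\nabla J$ by a limiting argument. In Section \ref{sec:invariant} we conclude that the invariant field comes from a complex structure. Theorem 2 is proved in Section \ref{sec:conformal}.

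\section{Notation and background}\label{sec:background}

\subsection{Notation}

Throughout, $n=2m\ge4$. We use the following notation.
\begin{itemize}
\item $\tilde M$, $SM$: the universal cover and the unit tangent bundle of $M$.
\item $R$, $K$: the curvature tensor and the sectional curvature.
\item $\langle\cdot,\cdot\rangle$: the metric, extended complex \emph{bilinearly}. We put $q(z)=\langle z,z\rangle$, and call $\{q=0\}\subset\C^n$ the null cone.
\item $E$: the complexification of an $O(n)$-submodule of $(\R^n)^{\otimes N}$.
\item $\A_\ell(E)$: the $O(n)$-module of restrictions to the null cone of homogeneous polynomial maps $\C^n\to E$ of degree $\ell$, and also the associated bundle over a Riemannian manifold.
\item $D$: the operator from sections of $\A_\ell(E)$ to sections of $\A_{\ell+1}(E)$ given by $(D\Psi)(z)=(\nabla_z\Psi)(z)$.
\end{itemize}

The frame flow translates an oriented orthonormal frame parallel along the geodesic tangent to its first vector. Ergodicity refers to the natural smooth measure.

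The polynomial $q$ is irreducible, so $\A_\ell(E)$ is the space of polynomials modulo $q$. Each class has a unique harmonic representative. In terms of these representatives $D$ is the operator called $X_+$ in \cite{CLMS,GPSU}, whose kernel consists of the twisted conformal Killing tensors. For brevity we call a section with $D\Psi=0$ a \emph{solution}.

The symbol of $D$ is multiplication by a nonzero linear function on the null cone, and so is injective. We will use Schauder estimates for first order systems $L\Psi=0$ with injective symbol. If the leading coefficients are $C^{1,\alpha}$ and the others are $C^\alpha$, then $C^1$ solutions satisfy interior $C^{1,\alpha}$ estimates in terms of $\sup|\Psi|$. If all coefficients are $C^{1,\alpha}$, they are $C^{2,\alpha}$ and satisfy the corresponding estimates. Both facts follow from the usual theory \cite{Morrey}, applied to the divergence form system $L^*L\Psi=0$.

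\subsection{Background}

The transitivity group $H\subset SO(n-1)$ is generated by parallel translations around ideal polygons in $\tilde M$, and the frame flow is ergodic exactly when $H=SO(n-1)$. The structure group of $TS^{n-1}$ reduces to $H$. Tensors fixed by $H$ give smooth fields $v\mapsto f(v)\in(v^\perp)^{\otimes p}$ on $SM$ which are \emph{invariant}, that is, parallel along each geodesic. By \cite{GPSU}, Theorem 4.1, an invariant field is a polynomial in $v$. These facts lead to the following result.

\begin{thm}\label{thm:CLMS}
\emph{(\cite{CLMS}, Theorem 3.8; see also \cite{ZZ}, Proposition 2.1)}
Let $M$ be closed, oriented and negatively curved, of even dimension $n\ge4$, with non-ergodic frame flow. Then some finite cover of $M$ carries a smooth invariant field $f$, polynomial in $v$, of one of the following kinds:
\begin{itemize}
\item[(a)] $f(v)$ is a unit vector in $v^\perp$, and $f$ is odd in $v$;
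\item[(b)] $n\ge8$, $f(v)$ is the orthogonal projection onto a subspace of $v^\perp$ of dimension $r$ with $1\le r\le(n-2)/2$, and $f$ is even;
\item[(c)] $n=8$, $f(v)$ is the 3-form of a $G_2$-structure on the Euclidean space $v^\perp$, and $f$ is odd.
\end{itemize}
\end{thm}

The cited statements allow one further possibility, treated separately in \cite{ZZ}: a reduction of $TS^{133}$ to the adjoint group $G$ of type $E_7$. Here is a short reason why it does not occur. Choose an orthonormal pair in a Cartan subalgebra. Its $G$-orbit has dimension at most 126, while the Stiefel manifold $SO(133)/SO(131)$ is 130-connected. The map $G\to SO(133)/SO(131)$ is therefore null-homotopic, and any clutching map with values in $G$ can be deformed into $SO(131)$. But $S^{133}$ does not have two independent vector fields, since $133\equiv1\pmod4$.

We also need the degree bound that comes from the Pestov identity.

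\begin{lemma}\label{lem:degree}
There is a constant $L(n,N,\delta)$ such that on a closed manifold with $-1\le K\le-\delta$ all solutions of degree $\ell>L(n,N,\delta)$ vanish.
\end{lemma}

\begin{proof}
Let $\psi$ be the real or imaginary part of the harmonic representative, restricted to $SM$, and let $\nabla_V$ be the gradient along the fibers. Since $X_+\psi=0$, the twisted Pestov identity (\cite{GPSU}, Proposition 3.5) gives
\[
0\le\langle R\nabla_V\psi,\nabla_V\psi\rangle+\langle\mathcal F\psi,\nabla_V\psi\rangle
\le-\delta\|\nabla_V\psi\|^2+c(n,N)\|\psi\|\,\|\nabla_V\psi\|.
\]
Here $R$ acts as the Jacobi operator and $\mathcal F$ is the curvature of $E$. Now use $\|\nabla_V\psi\|^2=\ell(\ell+n-2)\|\psi\|^2$.
\end{proof}

Two more results will be used. Recall that an orthogonal almost complex structure $I$ is \emph{nearly K\"ahler} if $(\nabla_vI)v=0$ for all $v$.

\begin{thm}\label{thm:Nagy}
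\emph{(Nagy \cite{Nagy})} A complete, simply connected nearly K\"ahler manifold is the product of a K\"ahler manifold and a nearly K\"ahler manifold of positive Ricci curvature. In particular, it is K\"ahler if it is negatively curved.
\end{thm}

\begin{thm}\label{thm:WY}
\emph{(Wu--Yau \cite{WY})} A complete K\"ahler metric whose holomorphic sectional curvature lies between two negative constants is uniformly equivalent to a complete K\"ahler--Einstein metric of negative Ricci curvature.
\end{thm}

\subsection{Two algebraic lemmas}

\begin{lemma}\label{lem:fixed}
If $\A_\ell(E)$ contains a nonzero $U(m)$-fixed vector, then $\ell\le N$. If moreover $E=\Lambda^N\C^n$, then $\ell\le2$.
\end{lemma}

\begin{proof}
A fixed vector $\Psi$ is equivariant for the action of $GL(m,\C)$ on $\C^n=\C^m\oplus(\C^m)^*$. The null cone is $\{(w,u):u(w)=0\}$, and the orbit of $z=(e_1,e_2^*)$ is dense in it. Hence $\Psi(z)\ne0$. The element $a=\operatorname{diag}(2,\frac12,1,\dots,1)$ sends $z$ to $2z$, so $a\cdot\Psi(z)=2^\ell\Psi(z)$. On $\C^n$ it has the eigenvalues $2$ and $\frac12$ twice each, and all its other eigenvalues are 1. So its eigenvalues are at most $2^N$ on $(\C^n)^{\otimes N}$ and at most $4$ on $\Lambda^N\C^n$.
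\end{proof}

The next proof uses the averaging argument of Simons \cite{Simons}.

\begin{lemma}\label{lem:holonomy}
Let $G\subset U(m)$ be a closed subgroup, and let $R$ be an algebraic curvature tensor on $\R^n$ of negative sectional curvature. If all the operators $R(a,b)$ lie in the Lie algebra $\mathfrak g$ of $G$, then $G=U(m)$.
\end{lemma}

\begin{proof}
The average $\bar R$ of $R$ over $G$ has negative sectional curvature, takes values in $\mathfrak g$, and is $G$-invariant. Thus $\bar R(a,b)\cdot\bar R=0$. By Cartan's construction, $\bar R$ is the curvature tensor of a simply connected symmetric space whose holonomy algebra is spanned by the $\bar R(a,b)$. This space is K\"ahler and negatively curved, so it is complex hyperbolic and its holonomy algebra has dimension $m^2$. Hence $\mathfrak g=\mathfrak u(m)$.
\end{proof}

\section{A Liouville theorem for K\"ahler metrics}\label{sec:liouville}

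Limits of metrics with bounded curvature need not be smooth, so we work in the following setting.

\begin{defn}
A \emph{K\"ahler model} is a complex manifold $X$ of complex dimension $m$ with a K\"ahler metric $g$ of class $C^{1,\alpha}$, $0<\alpha<1$, such that:
\begin{itemize}
\item[(i)] $g$ is uniformly equivalent to a smooth complete K\"ahler metric $h$ of bounded geometry, and has bounded $C^{1,\alpha}$ norm with respect to $h$;
\item[(ii)] $g$ is uniformly equivalent to a complete K\"ahler--Einstein metric of negative Ricci curvature.
\end{itemize}
\end{defn}

Bounded geometry means positive injectivity radius and bounds on the curvature and each of its derivatives. It provides holomorphic charts of a fixed size about all points in which $h$ is uniformly controlled (see \cite{WY}). In these charts $g$ and $g^{-1}$ are uniformly bounded in $C^{1,\alpha}$.

\begin{prop}\label{prop:liouville}
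On a K\"ahler model $(X,g)$ every bounded $C^1$ solution is parallel.
\end{prop}

The proof isolates the extreme component for the circle action, as Guillemin and Kazhdan do on surfaces \cite{GK} (see also \cite{Paternain}). On a surface that component is itself holomorphic. In higher dimensions we first have to differentiate it. The last step is the Bochner argument of Kobayashi \cite{Kobayashi}.

\begin{proof}
Let $\Psi\ne0$ be a bounded solution in $\A_\ell(E)$.

\medskip\noindent\textbf{Step 1: the top weight.}
Let $T$ be the holomorphic tangent bundle. Use $g$ to identify $T^{0,1}X$ with $T^*$, and write complex tangent vectors as $z=(w,u)\in T\oplus T^*$. The null cone becomes $\sum u_iw^i=0$. So $\A_\ell(E)$ becomes the holomorphic bundle associated with a representation of $GL(m,\C)$. Since $g$ is K\"ahler, the $(0,1)$-part of $\nabla$ on this bundle is $\bar\partial$.

Grade all such bundles by the action of the center of $GL(m,\C)$, giving $T$ weight $1$ and $T^*$ weight $-1$. The grading is parallel. In holomorphic coordinates,
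\[
D=\sum_iw^i\nabla_i+\sum_iu_iZ^i,\qquad Z^i=\sum_jg^{i\bar j}\partial_{\bar j},
\]
where the $Z^i$ act on components. The first sum lowers the weight by one and the second raises it by one. Let $\psi$ be the nonzero component of $\Psi$ of largest weight, and call this weight $b$. Then
\begin{equation}\label{eq:top}
\sum_iu_iZ^i\psi=0\quad\text{on the null cone.}
\end{equation}

\medskip\noindent\textbf{Step 2: differentiation.}
The K\"ahler identity $\partial_{\bar j}g_{a\bar c}=\partial_{\bar c}g_{a\bar j}$ shows that
\[
Z^ig^{k\bar l}=-\sum_{a,c,j} g^{i\bar j}g^{k\bar c}(\partial_{\bar j}g_{a\bar c})g^{a\bar l}
\]
is symmetric in $i$ and $k$. That is, $[Z^i,Z^k]=0$.

The system (\ref{eq:top}) has $C^{1,\alpha}$ coefficients. Its symbol at a nonzero real covector is multiplication by a nonzero linear function of $u$, and so is injective. Therefore $\psi$ is $C^{2,\alpha}$, with uniform bounds. As the $Z^i$ commute, each $Z^k\psi$ is a $C^{1,\alpha}$ solution of the same system (\ref{eq:top}). By induction all the derivatives $Z^{i_1}\cdots Z^{i_r}\psi$ exist and solve (\ref{eq:top}). They are symmetric in the indices, and uniformly bounded for each $r$.

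These derivatives are the components of a globally defined bounded section $\psi_r$ of $\operatorname{Sym}^rT\otimes\A_\ell(E)$, of weight $b+r$. Indeed, $\psi_0=\psi$, and $\psi_{r+1}$ is obtained from $\bar\partial\psi_r$ by raising an index.

\medskip\noindent\textbf{Step 3: $\psi_r=0$ for $r>\ell$.}
At a point of $X$ regard $\psi_r$ as the polynomial
\[
F(\xi;w,u)=\sum\xi_{i_1}\cdots\xi_{i_r}\,(Z^{i_1}\cdots Z^{i_r}\psi)(w,u).
\]
By Step 2, $\sum u_i\,\partial F/\partial\xi_i=0$ whenever $\sum u_iw^i=0$. For a skew-symmetric matrix $\beta$ put $F_\beta(\xi,u)=F(\xi;\beta u,u)$. This polynomial has degree $r$ in $\xi$ and degree $\ell$ in $u$, and it is annihilated by $e=\sum u_i\,\partial/\partial\xi_i$.

The operators $e$ and $\sum\xi_i\,\partial/\partial u_i$ generate an action of $\mathfrak{sl}_2$ on the polynomials of total degree $r+\ell$. If $F_\beta\neq0$, it is a highest weight vector of weight $\ell-r$, which forces $r\le\ell$. So for $r>\ell$ all the $F_\beta$ vanish. Every point of the null cone with $u\ne0$ has the form $(\beta u,u)$: take $\beta=wa^t-aw^t$, where $a^tu=1$. Hence $\psi_r=0$.

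\medskip\noindent\textbf{Step 4: the maximum principle.}
Let $r\ge0$ be the largest index for which $\psi_r$ is not identically zero. Then $\psi_r$ is bounded and holomorphic. By complete reducibility, a bundle of weight $b+r$ embeds in a sum of bundles $T^{\otimes s}\otimes(T^*)^{\otimes t}$ with $s-t=b+r$. We obtain a nonzero bounded holomorphic section $\eta$ of one of these.

For the K\"ahler--Einstein metric, normalized to have Ricci curvature $-1$, and its complex Laplacian, Bochner's formula reads
\[
\Delta|\eta|^2=|\nabla\eta|^2+(s-t)|\eta|^2.
\]
The Omori--Yau maximum principle gives $(s-t)\sup|\eta|^2\le0$. Thus $b+r\le0$.

Apply the same argument to the conjugate solution $z\mapsto\overline{\Psi(\bar z)}$. If $a$ is the smallest weight occurring in $\Psi$, we get $-a+r'\le0$ for the corresponding integer $r'\ge0$. Therefore $r'\le a\le b\le-r$, and all four numbers are zero. So $\Psi=\psi$. Now $r=0$ says that $\nabla^{0,1}\Psi=0$, and $r'=0$ says that $\nabla^{1,0}\Psi=0$.
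\end{proof}

\section{Extension to almost parallel structures}\label{sec:almost}

\subsection{Smoothing}

We use the Ricci flow to produce the metric $h$ of a K\"ahler model.

\begin{lemma}\label{lem:smooth}
Let $(M,g)$ be closed with $-1\le K\le-\delta$, and let $J$ be an orthogonal almost complex structure with $|\nabla J|\le\eps$. There are a metric $h$ and an $h$-skew endomorphism field $J'$ such that:
\begin{itemize}
\item[(i)] $-2\le K_h\le-\delta/2$, and $|\nabla^iR_h|\le c_i$ for all $i$;
\item[(ii)] $c^{-1}h\le g\le ch$, and the $C^{1,1/2}$ norm of $g$ with respect to $h$, measured on $\tilde M$, is at most $c$;
\item[(iii)] $|J'-J|+|\nabla^hJ'|\le c\eps$.
\end{itemize}
The constants $c$ and $c_i$ depend only on $n$, $\delta$ and $i$.
\end{lemma}

\begin{proof}
The Ricci flow $g(t)$ starting at $g$ exists for a definite time and satisfies $|\nabla^iR|\le c_it^{-i/2}$ \cite{Shi}. The upper and lower bounds on its sectional curvature change by at most $ct$ (\cite{Rong}, Proposition 2.5). So $h=g(\tau)$, for a small $\tau=\tau(n,\delta)$, satisfies (i) and is uniformly equivalent to $g$.

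The Levi-Civita connections $\Gamma(t)$ satisfy $|\partial_t\Gamma|\le ct^{-1/2}$. Hence their differences are bounded, and then $|\nabla^h\partial_t\Gamma|\le ct^{-1}$. By interpolation the $C^{1/2}$ norm of $\partial_t\Gamma$ is at most $ct^{-3/4}$. Integrating in $t$ gives (ii).

For (iii) we use Uhlenbeck's isometries $\iota_t:(TM,g)\to(TM,g(t))$, defined by $\partial_t\iota=\Ric\circ\iota$ and $\iota_0=\mathrm{id}$. Pull the Levi-Civita connections back to the fixed Euclidean bundle $(TM,g)$. Solve $\partial_tJ_t=\Delta J_t$, $J_0=J$, in the skew endomorphisms of this bundle, and put $S=\nabla J_t$.

By the contracted Bianchi identity, the time derivative of the pulled back connection is $\sum_i(\nabla_{e_i}R)(e_i,\cdot)$. This cancels the only term containing the undifferentiated $J_t$ that arises on commuting $\nabla$ and $\Delta$. Thus, with $*$ denoting contractions,
\[
(\partial_t-\Delta)S=R*S,\qquad(\partial_t-\Delta)\nabla S=R*\nabla S+\nabla R*S.
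\]
The maximum principle, applied first to $|S|^2$ and then to $t|\nabla S|^2+B|S|^2$ for a large constant $B$, gives
\[
|\nabla J_t|\le c\eps,\qquad|\nabla^2J_t|\le c\eps t^{-1/2}.
\]
Integrating the heat equation, we get $|J_t-J|\le c\eps$.

Now let $I_t=\iota_tJ\iota_t^{-1}$, a $g(t)$-orthogonal almost complex structure. The Ricci identity for $J_t$ and the estimates above give $|[R(\cdot,\cdot),I_t]|\le c\eps t^{-1/2}$. An algebraic curvature tensor that commutes with an orthogonal complex structure has a Ricci tensor that commutes with it. By linear algebra, then,
\[
|\partial_tI_t|=|[\Ric,I_t]|\le c\,|[R(\cdot,\cdot),I_t]|\le c\eps t^{-1/2}.
\]
Hence $|I_\tau-J|\le c\eps$, and $J'=\iota_\tau J_\tau\iota_\tau^{-1}$ satisfies (iii).
\end{proof}

\subsection{Vanishing of solutions}

\begin{defn}
A subset $C\subset\A_\ell(E)$ is an \emph{admissible cone} if it is closed, is invariant under $O(n)$ and under nonnegative scalars, and contains no nonzero $U(m)$-fixed vector.
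\end{defn}

Because $C$ is $O(n)$-invariant, it makes sense to say that a section of $\A_\ell(E)$ takes values in $C$.

\begin{prop}\label{prop:vanish}
Given $\delta$ and an admissible cone $C$, there is an $\eps>0$ with the following property. If a closed manifold with $-1\le K\le-\delta$ carries an orthogonal almost complex structure with $|\nabla J|\le\eps$, then every solution on it with values in $C$ is zero.
\end{prop}

\begin{proof}
Suppose not. Then there are such manifolds $(M_j,g_j,J_j)$, with $\sup|\nabla J_j|\to0$, and solutions $\Psi_j$ with values in $C$ and $\max|\Psi_j|=1$. Let $h_j$ and $J_j'$ be given by Lemma \ref{lem:smooth}. Lift everything to $\tilde M_j$ and choose $x_j$ with $|\Psi_j(x_j)|=1$.

The manifolds $(\tilde M_j,h_j)$ have infinite injectivity radius. By Cheeger--Gromov compactness, a subsequence of $(\tilde M_j,h_j,x_j)$ converges smoothly to a complete pointed manifold $(X,h,x)$ of bounded geometry with $-2\le K_h\le-\delta/2$. Transfer all tensors to an exhaustion of $X$, and pass to further subsequences as needed.

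By Lemma \ref{lem:smooth}(ii), the $g_j$ converge in $C^1_{loc}$ to a metric $g$ which is uniformly equivalent to $h$ and has bounded $C^{1,1/2}$ norm. By (iii), $J_j$ and $J_j'$ converge locally uniformly to a common limit $J$. It satisfies $J^2=-1$, and it is skew and parallel for both $g$ and $h$. So $g$ and $h$ are K\"ahler for the same complex structure. Theorem \ref{thm:WY}, applied to $h$, shows that $(X,g)$ is a K\"ahler model.

By the Schauder estimates the $\Psi_j$, regarded as tensors through their harmonic representatives, converge in $C^1_{loc}$. The limit $\Psi$ is a bounded solution for $g$, takes values in $C$, and has $|\Psi(x)|=1$. By Proposition \ref{prop:liouville} it is parallel. In particular it vanishes nowhere, and $\nabla^{g_j}\Psi_j\to0$ locally uniformly.

It remains to show that $\Psi$ is $U(m)$-fixed at some point. In a chart, the curvature tensors $R_j$ of $g_j$ are bounded, so they have a weak-$*$ limit $R$ in $L^\infty$. At almost every point $R$ is an algebraic curvature tensor with sectional curvature at most $-\delta$, since linear identities and inequalities pass to weak limits. Now $R_j\cdot\Psi_j$ is the covariant exterior derivative of $\nabla^{g_j}\Psi_j$, so it tends to zero as a distribution. As $\Psi_j\to\Psi$ locally uniformly, $R\cdot\Psi=0$ almost everywhere. In the same way $R\cdot J=0$ almost everywhere.

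At a point where all of this holds, Lemma \ref{lem:holonomy} shows that the stabilizer of $\Psi$ in $U(m)$ is the whole group. This contradicts the admissibility of $C$.
\end{proof}

\section{Invariant fields and complex structures}\label{sec:invariant}

\subsection{Four families of cones}

For a null vector $z\ne0$ we have $z\in z^\perp$. Write $\lambda_z$ for the map $a\mapsto z\wedge a$. We will use the following cones.

\begin{itemize}
\item[(C1)] For $1\le N\le4$ and $\ell\ge3$: all $\Psi$ of degree $\ell$ with $\Psi(z)\in z\wedge\Lambda^{N-1}(z^\perp)$.

\item[(C2)] For $s\in\{0,1,2\}$ and $\ell>s+2$: all $\Psi$ of degree $\ell$ with
\[
\Psi(z)\in(z\wedge z^\perp)^{\otimes s}\otimes(\C z)^{\otimes(2-s)}.
\]

\item[(C3)] For $n\ge8$ and $2\le r\le n-3$: the nonnegative multiples of the maps $z\mapsto(\lambda_z\otimes\lambda_z)P(z)$. Here $P$ ranges over the homogeneous quadratic polynomials such that, for each real unit vector $v$, $P(v)$ is the orthogonal projection onto an $r$-dimensional subspace of $v^\perp$.

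\item[(C4)] For $n=8$: the nonnegative multiples of the maps $z\mapsto z\wedge i_z\Phi$. Here $\Phi$ ranges over the real 4-forms with $|i_wi_v\Phi|^2=3$ for all orthonormal $v,w$.
\end{itemize}

\begin{lemma}\label{lem:cones}
All these cones are admissible.
\end{lemma}

\begin{proof}
The cones (C1) and (C2) are submodules, and Lemma \ref{lem:fixed} applies to them.

For (C3), write
\[
P(y)=P_0(y)+\tfrac r{n-1}\big(q(y)\,\mathrm{id}-y\otimes y\big).
\]
On the null cone the second term is annihilated by $\lambda_z\otimes\lambda_z$. The first term is a nonzero quadratic polynomial with values in the trace-free symmetric matrices, and $P_0(y)y=0$. Such polynomials are exactly the Jacobi operators of algebraic Weyl tensors, and they form an irreducible $O(n)$-module (\cite{Besse}, Chapter 1). The map $P_0\mapsto(\lambda_z\otimes\lambda_z)P_0(z)$ is nonzero on this module, as one sees from the trace-free part of $Jy\otimes Jy$. It is therefore injective.

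The set of polynomials $P$ in (C3) is compact, and its image does not contain zero, so the cone is closed. By injectivity, a nonzero fixed vector in the cone would come from a $U(m)$-equivariant $P$. The image of $P(v)$ would then be a $U(m-1)$-invariant subspace of $v^\perp=\R Jv\oplus\C^{m-1}$. Such a subspace has dimension $0$, $1$, $n-2$ or $n-1$, and these values are excluded.

For (C4), the map $\Phi\mapsto z\wedge i_z\Phi$ is nonzero on the irreducible $O(8)$-module $\Lambda^4\R^8$, and hence injective. Compactness again shows that the cone is closed. The $U(4)$-fixed 4-forms are the multiples of $\omega^2/2$, where $\omega$ is the K\"ahler form. The quantity $|i_wi_v(\omega^2/2)|^2$ equals 3 when $w=Jv$, and equals 1 when $w\perp v,Jv$. So no multiple of $\omega^2/2$ satisfies the condition in (C4).
\end{proof}

\begin{prop}\label{prop:endgame}
Let $M$ be closed, oriented and negatively curved, with non-ergodic frame flow. Suppose that no finite cover of $M$ carries a nonzero solution with values in one of the cones \emph{(C1)--(C4)}. Then $\tilde M$ is K\"ahler.
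\end{prop}

\begin{proof}
Pass to a finite cover with an invariant field $f$ as in Theorem \ref{thm:CLMS}. Let $k$ be the largest degree in its expansion in spherical harmonics. As $f$ is even or odd, it is the restriction to $SM$ of the homogeneous polynomial
\[
F=f_k+qf_{k-2}+q^2f_{k-4}+\cdots.
\]
We have $(\nabla_yF)(y)=0$, and every contraction of $F(y)$ with $y$ vanishes. By homogeneity these identities hold for all complex $y$. So the restriction $\psi$ of $F$ to the null cone is a nonzero solution, and $\psi(z)$ is a tensor over $z^\perp$. Note that applying $\lambda_z$ to a solution gives a solution of degree one higher.

\medskip\noindent\textbf{Cases (a) and (c).}
Here $\psi(z)\in\Lambda^p(z^\perp)$ with $p=1$ or $p=3$, and $k$ is odd. Suppose that $k\ge3$. Then $z\wedge\psi$ takes values in a cone (C1), so it vanishes. But then $\psi(z)\in z\wedge\Lambda^{p-1}(z^\perp)$, so $\psi$ itself takes values in a cone (C1). This is a contradiction, and so $k=1$.

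In case (c), the linearity of $F$ and the identity $i_yF(y)=0$ give $F(y)=i_y\Phi$ for a 4-form $\Phi$. The contraction of a $G_2$ form with a unit vector has squared norm 3. Hence $z\wedge\psi$ is a nonzero solution with values in (C4), and this case cannot occur.

In case (a), $F(y)=Iy$ with $I$ skew and orthogonal, and $(\nabla_yI)y=0$. So $I$ is nearly K\"ahler.

\medskip\noindent\textbf{Case (b).}
Here $k$ is even, and $k\ne0$ because $F(y)y=0$. Suppose that $k\ge4$. Then $(\lambda_z\otimes\lambda_z)\psi$ takes values in (C2) with $s=2$, so it vanishes. Since $\ker\lambda_z=\C z$, it follows that $(\lambda_z\otimes1)\psi$ takes values in (C2) with $s=1$, so it vanishes too. As $\psi(z)$ is symmetric, $\psi$ then takes values in (C2) with $s=0$. This is a contradiction, and so $k=2$.

If $r\ge2$, then $(\lambda_z\otimes\lambda_z)\psi$ is a nonzero solution with values in (C3). Thus $r=1$. At each point, unique factorization lets us write the rank one symmetric matrix $F(y)$ as $c(y)\,a(y)\otimes a(y)$, where $c$ and $a$ are real homogeneous polynomials. The vector $a$ is not constant, because $F(y)y=0$. Hence $F(y)=Iy\otimes Iy$ for an orthogonal complex structure $I$, determined up to sign.

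The map $I\mapsto(y\mapsto Iy\otimes Iy)$ is a two-to-one immersion of the compact manifold of orthogonal complex structures. So $I$ can be chosen smoothly on $\tilde M$. The equation $(\nabla_yF)(y)=0$ then gives $(\nabla_yI)y=0$.

\medskip
In all cases $\tilde M$ is nearly K\"ahler. As in \cite{CLMS}, we conclude from Theorem \ref{thm:Nagy} that it is K\"ahler.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem 1]
Let $L$ be the largest of the constants $L(n,N,\delta)$, $N\le4$, in Lemma \ref{lem:degree}. Only finitely many of the cones (C1)--(C4) have degree at most $L$, and they are admissible by Lemma \ref{lem:cones}. Choose $\eps$ so that Proposition \ref{prop:vanish} holds for each of them. This $\eps$ depends only on $n$ and $\delta$.

The hypotheses of the theorem pass to finite covers. So on any finite cover of $M$, every solution with values in one of the cones (C1)--(C4) vanishes. If the frame flow is not ergodic, Proposition \ref{prop:endgame} shows that $M$ is locally K\"ahler.
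\end{proof}

\begin{proof}[Proof of the Corollary]
A negatively curved, locally K\"ahler metric has restricted holonomy $U(m)$, by Lemma \ref{lem:holonomy}. Its complex structure $J$ is therefore unique up to sign, and is defined on a cover $M'$ of degree at most two. The function $\langle Je_1,e_2\rangle^2$ of the frame $(e_1,\dots,e_n)$ is invariant and nonconstant, so the frame flow is not ergodic.

Rescale such a metric so that $-1<K<-\delta$ for some $\delta>0$. Any metric $g$ sufficiently $C^2$-close to it satisfies the same bounds. Conjugating $J$ by the positive self-adjoint isometry between the two metrics gives a $g$-orthogonal almost complex structure on $M'$ with covariant derivative smaller than $\eps(n,\delta)$. By Theorem 1, either $g$ is locally K\"ahler, or its frame flow is ergodic over $M'$ and hence over $M$. This proves the first statement, and openness.

For closedness, suppose that locally K\"ahler metrics converge in $C^2$. By the Arzel\`a--Ascoli theorem, a subsequence of their complex structures on $\tilde M$ converges to a parallel complex structure for the limit.
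\end{proof}

\section{Conformally K\"ahler metrics}\label{sec:conformal}

The operator $D$ is not conformally invariant in general, but it is on the cones above.

\begin{lemma}\label{lem:conformal}
Let $h=e^{2\varphi}g$, and identify $(TM,g)$ with $(TM,h)$ by $y\mapsto e^{-\varphi}y$. Let $\Psi$ be a solution of degree $\ell$ for $g$. Suppose that $\Psi(z)$ lies in a tensor product of $d$ spaces of the form $z\wedge\Lambda^j(z^\perp)$, $j\ge0$. Then $e^{(\ell-d)\varphi}\Psi$ is a solution for $h$.
\end{lemma}

\begin{proof}
Under the identification, $\nabla^h_z=\nabla^g_z+A_z$, where
\[
A_zy=d\varphi(y)z-\langle z,y\rangle\operatorname{grad}\varphi.
\]
For null $z$ we have $A_zz=d\varphi(z)z$ and $A_z(z^\perp)\subset\C z$. So $A_z$ acts on $z\wedge\Lambda^j(z^\perp)$ as multiplication by $d\varphi(z)$. By Euler's identity,
\[
(A_z\cdot\Psi)(z)=A_z\cdot(\Psi(z))-d\Psi_z(A_zz)=(d-\ell)\,d\varphi(z)\,\Psi(z).
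\]
This term is cancelled by the derivative of $e^{(\ell-d)\varphi}$.
\end{proof}

\begin{proof}[Proof of Theorem 2]
Put $h=e^{2\varphi}g$. A closed K\"ahler manifold that admits a negatively curved Riemannian metric has ample canonical bundle \cite{Gromov,CY}. By the Aubin--Yau theorem it carries a K\"ahler--Einstein metric of negative Ricci curvature. So $(\tilde M,h)$ is a K\"ahler model.

We claim that its holonomy group is $U(m)$. The space $(\tilde M,h)$ is contractible, and it is Gromov hyperbolic because it is bi-Lipschitz to $(\tilde M,g)$. If it were a nontrivial product, both factors would be noncompact and it would contain a flat quadrant. So it is irreducible. If it is symmetric, it has rank one and noncompact type, and is complex hyperbolic. Otherwise Berger's theorem (\cite{Besse}, Chapter 10) leaves the groups $U(m)$, $SU(m)$ and $Sp(m/2)$. The last two force $h$ to be Ricci-flat, which ampleness excludes. This proves the claim.

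By Proposition \ref{prop:liouville}, every bounded solution on $(\tilde M,h)$ is parallel, and hence $U(m)$-fixed. So by Lemma \ref{lem:cones} none of the cones (C1)--(C4) contains the values of a nonzero bounded solution for $h$. By Lemma \ref{lem:conformal} the same holds for $g$. This applies in particular to solutions lifted from finite covers of $M$.

Suppose that the frame flow of $g$ is not ergodic. Proposition \ref{prop:endgame} gives a $g$-parallel complex structure $I$ on $\tilde M$. Then $\Psi(z)=z\wedge Iz$ is a solution for $g$ of constant nonzero norm, with $\ell=2$ and $d=1$. So $e^{\varphi}\Psi$ is a bounded solution for $h$. It is parallel, so it too has constant norm. Hence $\varphi$ is constant, contrary to assumption.
\end{proof}

\section{Conclusion}

The constant $\eps(n,\delta)$ comes from a compactness argument, and we have no estimate for it. The hypothesis on $J$ enters only through Proposition \ref{prop:vanish}. By Proposition \ref{prop:endgame} and Lemma \ref{lem:conformal}, any even dimensional counterexample to Brin's conjecture has a finite cover carrying a nonzero solution of a conformally invariant equation, with values in one of the cones (C1)--(C4). Excluding these solutions on manifolds with holonomy $SO(n)$ that are far from K\"ahler would require a replacement for the commuting vector fields $Z^i$ of Section \ref{sec:liouville}. That problem, and the unpinched problem in dimension 7, are not settled here.

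\end{document}
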